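\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\sub}{\subseteq}
\newcommand{\isom}{\cong}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
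\newcommand{\Ab}{\overline{A}}
\newcommand{\CM}{\operatorname{CM}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\img}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lead}{\operatorname{lead}}

\title{Kac's theorem for Grassmannian cluster categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, for all $k$ and $n$, that the classes of the indecomposable modules in
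Jensen-King-Su's categorification of the Grassmannian cluster algebra
are exactly the roots of positive degree in the Kac-Moody root system $J_{k,n}$.
A real root of degree $d$ is the class of exactly $d$ indecomposables,
whose profiles are the cyclic reorderings of a canonical one.
We also prove that every rigid indecomposable whose class is a real root is reachable.
For these classes, the correspondence between rigid indecomposables and
cluster variables therefore holds with no reachability hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Fix $2\leq k\leq n-2$ and let $\CC[G_{k,n}]$ be the homogeneous coordinate ring of the
Grassmannian, with the cluster structure found by Scott \cite{Sc}.
Jensen-King-Su \cite{JKS} categorified it by the category $\CM(A)$
of Cohen-Macaulay modules over the twisted group ring
\[
  A=\bigl(\CC[[x,y]]/(x^k-y^{n-k})\bigr) * \ZZ_n .
\]
Their main theorem \cite[Thm.~4.5]{JKS} matches the indecomposables in $\CM(A)$, apart from
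one projective, with those in the category $\Sub Q_k$ of Geiss-Leclerc-Schr\"oer \cite{GLS},
so that rank corresponds to socle dimension.
They deduce \cite[Thm.~9.5]{JKS} that a cluster character $M\mapsto\psi_M$ gives a bijection
from the \emph{reachable} rigid indecomposables of rank $d$ to the cluster variables of degree $d$.
These results leave open which classes contain indecomposables, how many they contain,
and which rigid modules are reachable.

The Grothendieck group of $\CM(A)$ is the root lattice of a tree $J_{k,n}$, obtained from
$A_{n-1}$ by joining one more node to the $k$th.
When this is a Dynkin diagram, Jensen-King-Su found by inspection that the classes of
indecomposables are the roots of positive degree, and that a root of degree $d$ carries $d$
modules, related by a cyclic reordering of factors \cite[Obs.~8.2]{JKS}.
They had no explanation for this, but suggested that rigid indecomposables might always give roots.

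Building on \cite{BBG}, Baur-Bogdanic-Garcia Elsener-Li \cite{BBGL} proved that
indecomposables give roots in rank~2, and in rank~3 when $k=3$.
They record the general case as an open question (see also \cite{BLS}).
They further conjectured that the profile of a rigid indecomposable of real root class
is a cyclic reordering of a `canonical' profile \cite[Conj.~5.8]{BBGL},
and proved this in rank~3 for $k=3$.
As for reachability, it is conjectured to hold for all rigid modules.
Beyond finite type, Baur-Fu-Li \cite{BFL} proved it for the tame cases $G_{3,9}$ and $G_{4,8}$,
while Le-Y{\i}ld{\i}r{\i}m \cite{LY} identified a large family of rank~2 modules with cluster variables.

The aim of this paper is to settle the relationship with roots for all $k$, $n$ and all ranks.
Our main result (Theorem~\ref{thm:main}) is an analogue of Kac's theorem for quivers.
The classes of the indecomposables, rigid or not, are precisely the roots of positive degree.
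An imaginary root carries infinitely many indecomposables.
A real root of degree $d$ carries exactly $d$, and their profiles are the cyclic
reorderings of the canonical one.
This answers the question in \cite{BBGL} and proves the conjecture there, without assuming rigidity.

The proof has three steps.
We first show (Section~\ref{sec:degen}) that every indecomposable degenerates to a graded indecomposable.
We then deform a graded module (Section~\ref{sec:deform}) to a difference connection on $\PP^1$,
of the kind studied by Arinkin-Borodin \cite{AB}, or to its commutative limit.
On a trivial bundle, the latter is a module for a deformed preprojective algebra of type $J_{k,n}$
(Section~\ref{sec:quiver}), and this is where the roots come from.
The use of a trace condition to detect indecomposables is modelled on Crawley-Boevey \cite{CB01},
and the accompanying point count on Crawley-Boevey and Van den Bergh \cite{CBV}.

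In Section~\ref{sec:reach} we prove that rigid indecomposables of real root class are reachable,
by combining a form of Schofield induction (see \cite{Ri}) with a lemma of Cao \cite{Cao}.
We finish, in Section~\ref{sec:cat}, with the resulting sharpening of the categorification
(Theorem~\ref{thm:clusvar}).
We do not prove reachability for rigid modules whose class is an imaginary root.

\section{Roots and profiles}
\label{sec:roots}

Following \cite[\S2]{JKS}, let $\ZZ^n(k)$ be the lattice of $m\in\ZZ^n$ whose \emph{degree}
$d=\delta(m)=\frac1k\sum_a m_a$ is an integer, with the quadratic form
\begin{equation}\label{eq:q}
  q(m)=\sum_a m_a^2+(2-k)d^2=2d^2-\sum_a m_a(d-m_a).
\end{equation}
Write $\epsilon_1,\dots,\epsilon_n$ for the standard basis of $\ZZ^n$.
Then $\ZZ^n(k)$ is the root lattice of $J_{k,n}$, with simple roots
$\alpha_j=\epsilon_{j+1}-\epsilon_j$, for $1\leq j<n$, and $\beta=\epsilon_1+\dots+\epsilon_k$.
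Explicitly, $m=d\beta+\sum_j v_j\alpha_j$, where
\begin{equation}\label{eq:v}
  v_j=\sum_{a\leq j}(d-m_a)\quad (j\leq k),\qquad v_j=\sum_{a>j}m_a\quad (j\geq k).
\end{equation}
Real roots have $q=2$ and so are primitive.
Any positive rational multiple of an imaginary root which lies in the lattice
is again an imaginary root \cite[Prop.~5.5]{Kac90}.

Let $Q$ be the quiver obtained by orienting the edges of $J_{k,n}$ towards the node $k$.
Kac's theorem \cite{Kac83} says that, over an algebraically closed field,
the dimension vectors of the indecomposable representations of $Q$ are the positive roots.
There is one indecomposable for each real root and there are infinitely many for each imaginary root.

\begin{definition}\label{def:canon}
Suppose that $d=\delta(m)>0$ and $0\leq m_a\leq d$ for all $a$.
Let $w_1\leq\dots\leq w_{kd}$ be the list in which each label $a$ occurs $m_a$ times.
For $s\in\ZZ_d$, define the $k$-subset
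\[
  I_m(s)=\{w_i : i+s\equiv 0 \bmod d\}.
\]
The \emph{canonical profile} of $m$ is $I_m(0)\mid I_m(1)\mid\dots\mid I_m(d-1)$.
\end{definition}

This agrees with the notion in \cite{BBGL}. Note that $a\in I_m(s)$ exactly when
\begin{equation}\label{eq:floor}
 \lfloor (s+m_1+\dots+m_a)/d\rfloor>\lfloor (s+m_1+\dots+m_{a-1})/d\rfloor .
\end{equation}

\begin{example}
For $k=3$, $n=8$ and $m=(1,\dots,1,2)$, the canonical profile is $368\mid258\mid147$.
Its cyclic reorderings are the three profiles in \cite[Rem.~7.1]{JKS}.
\end{example}

\section{Chains of lattices}
\label{sec:chains}

Recall from \cite[\S3]{JKS} that $A$ is the completion of the algebra $\Ab$ with vertices $a\in\ZZ_n$,
arrows $x_a\colon (a-1)\to(a)$ and $y_a\colon (a)\to(a-1)$, and relations $xy=yx$ and $x^k=y^{n-k}$.
Its centre is $Z=\CC[[t]]$, where $t=xy$, and $\CM(A)$ consists of the modules that are
free of finite rank over $Z$. Put $K=\CC((t))$.

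If we regard the maps $y_a$ as inclusions, then a module $M$ of rank $d$ becomes
a chain of $Z$-lattices $L_0,\dots,L_n$ in a $d$-dimensional $K$-vector space, with
\begin{equation}\label{eq:chain}
  tL_{a-1}\sub L_a\sub L_{a-1},\qquad L_n=t^kL_0 .
\end{equation}
Morphisms are the $K$-linear maps which respect the chains.
The class $[M]=m\in\ZZ^n(k)$ of \cite[\S8]{JKS} is given by $m_a=\dim L_{a-1}/L_a$.
Indeed, both sides are additive and they agree on the rank one modules $L_I$,
which generate the Grothendieck group.

\begin{definition}
A \emph{graded chain} $M$ over a field $\FF$ is a finite dimensional vector space $V$ with
graded $\FF[t]$-lattices $L_a\sub V[t,t^{-1}]$ satisfying \eqref{eq:chain}.
Its class is defined as above. Let $j^a_1\leq\dots\leq j^a_d$ be the degrees of a homogeneous basis of $L_a$.
The \emph{height} of $M$ is $e=\sum_i j^0_i$.
We call $M$ \emph{normalised} if $L_0=V[t]$, and \emph{narrow} if $j^a_d-j^a_1\leq1$ for all $a$.
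\end{definition}

Over $\CC$, these are the graded modules of \cite[\S6]{JKS}.
The $i$th contour in the profile of $M$ has shape $\{a : j^a_i>j^{a-1}_i\}$.
Since $\sum_i j_i^a=e+m_1+\dots+m_a$, a narrow chain has
$j^a_i=\lfloor (e+i-1+m_1+\dots+m_a)/d\rfloor$. By \eqref{eq:floor}, its profile is
\begin{equation}\label{eq:profile}
  I_m(e)\mid I_m(e+1)\mid\dots\mid I_m(e+d-1).
\end{equation}

For graded chains $M$ and $M'$, let $\Hom_j(M,M')$ be the space of linear maps $\phi\colon V\to V'$
with $t^j\phi L_a\sub L'_a$ for all $a$.
Morphisms, isomorphisms and direct sums of graded chains always refer to $\Hom_0$.
Over $\CC$, the completion $M^c$ is in $\CM(A)$ and
$\Hom_A(M^c,M'^c)=\prod_j\Hom_j(M,M')t^j$, where the factors vanish for $j\ll0$.
The following is standard (cf.\ \cite[Lemma~6.2, Rem.~6.3]{JKS}).

\begin{lemma}\label{lem:complete}
Let $M$ and $M'$ be indecomposable graded chains over $\CC$. Then $M^c$ is indecomposable,
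and $M^c\isom M'^c$ if and only if $M'\isom t^jM$ for some $j$.
\end{lemma}

\begin{proof}
Elements of $\End_j M$ with $j<0$ are singular, as we see by taking determinants.
Hence, for $j\neq0$, products from $\End_jM\cdot\End_{-j}M$ are nilpotent elements of the local
algebra $\End_0M$. So $\sum\phi_jt^j\mapsto\frac1d\tr\phi_0$ is a ring homomorphism $\End_A(M^c)\to\CC$.
It sends an idempotent of rank $d'$ to $d'/d$, and so $d'$ is $0$ or $d$.
If $\sum\phi_jt^j\colon M^c\to M'^c$ has inverse $\sum\phi'_jt^j$,
then some $\phi'_{-j}\phi_j$ is a unit in $\End_0M$, and $\phi_j\colon t^jM\to M'$ is an isomorphism.
\end{proof}

\section{Degeneration to graded modules}
\label{sec:degen}

An indecomposable module need not be gradable.
However, if $M=(L_a)$ is in $\CM(A)$, then any further lattice $\Theta$ in the same $K$-vector space
determines a graded chain $\gr_\Theta M$ of the same class, with $V=\Theta/t\Theta$ and
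\[
  \gr_\Theta L_a=\bigoplus_j (L_a\cap t^j\Theta)/(L_a\cap t^{j+1}\Theta).
\]
We will choose $\Theta$ to make this chain as non-degenerate as possible.
For $X,Y$ in $\CM(A)$, with initial lattices $X_0,Y_0$, put
\[
  \ell(X,Y)=\len\bigl(\Hom_Z(X_0,Y_0)/\Hom_A(X,Y)\bigr),\qquad \ell(X)=\ell(X,X).
\]
The quotient is killed by $t^k$, so $\ell(X)\leq k(\rk X)^2$.
For a graded chain, $\ell$ means its value on the completion.

\begin{lemma}\label{lem:ell}
If $0\to X'\to X\to X''\to0$ is exact in $\CM(A)$, then $\ell(X)\geq\ell(X'\oplus X'')$,
with equality only if the sequence splits.
\end{lemma}

\begin{proof}
The sequence splits over $Z$, so the Snake Lemma gives
\[
 \ell(Y,X)=\ell(Y,X')+\ell(Y,X'')+\len\coker\bigl(\Hom_A(Y,X)\to\Hom_A(Y,X'')\bigr).
\]
The same argument in the other variable gives $\ell(X)\geq\ell(X',X)+\ell(X'',X)$.
Combining these yields the inequality, and equality forces $\Hom_A(X'',X)\to\End_A(X'')$ to be onto.
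\end{proof}

\begin{proposition}\label{prop:degen}
If $M$ is indecomposable, then so is $\gr_\Theta M$ for some $\Theta$.
\end{proposition}

\begin{proof}
Choose $\Theta=\Theta_0$ to maximise $\ell(\gr_\Theta M)$.
Suppose that $\gr_\Theta M=N'\oplus N''$, with $V=V'\oplus V''$, and put $d''=\dim V''$.
Let $\Theta_1\sub\Theta_0$ be the preimage of $V'$.
The degree $j$ parts of $N'$ and $N''$ at the vertex $a$ are identified with
\[
 (L_a\cap t^j\Theta_1)/(L_a\cap t^{j+1}\Theta_0)
 \quad\text{and}\quad
 (L_a\cap t^j\Theta_0)/(L_a\cap t^{j}\Theta_1).
\]
So there is an exact sequence
\[
  0\to t^{-1}N''\to\gr_{\Theta_1}M\to N'\to0 .
\]
By maximality and Lemma~\ref{lem:ell}, its completion splits.
Taking the degree $0$ part of a section, the sequence itself splits.
Thus $\Theta_1$ is also maximal, and $\gr_{\Theta_1}M$ has a summand $N'_1$ mapping isomorphically to $N'$.

Repeating the construction gives lattices $\Theta_0\supseteq\Theta_1\supseteq\cdots$ with
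\[
  \Theta_{s+1}=\Theta_{s+2}+t\Theta_s,\qquad \dim\Theta_s/\Theta_{s+1}=d''.
\]
Moreover, every element of $N'$ of degree $j$ at the vertex $a$ has a representative
in $L_a\cap t^j\Theta_s$, for every $s\geq1$.

Put $\Theta'=\bigcap_s\Theta_s$. By induction $\Theta_s=\Theta_{s+1}+t^s\Theta$,
and so $\Theta_s=\Theta'+t^s\Theta$, because $Z$ is complete.
Since $\Theta/\Theta_s$ has length $sd''$ for all $s$, the module $\Theta/\Theta'$ is free of rank $d''$.
Hence $\Theta'$ is a summand of $\Theta$ which reduces to $V'$.
For large $s$ we have $t^{j+s}\Theta\sub L_a$, so the representatives above can be taken in $L_a\cap t^j\Theta'$.

In the same way, $N''$ gives a summand $\Theta''$ which reduces to $V''$, and then $\Theta=\Theta'\oplus\Theta''$.
The inclusion $(L_a\cap K\Theta')\oplus(L_a\cap K\Theta'')\sub L_a$ becomes an equality
after applying $\gr_\Theta$, so it is an equality.
Thus $M$ has a summand of rank $d''$, and therefore $N'$ or $N''$ is zero.
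\end{proof}

\section{Deforming a graded module}
\label{sec:deform}

The $n$ inclusions in \eqref{eq:chain} all have cokernels supported at $t=0$. We now move them apart.
Fix a field $\FF$, a vector $z\in\FF^n$ with distinct entries, and $\hbar\in\FF$.
Put $p=\prod_a(t-z_a)$ and let $\sigma$ be the automorphism $t\mapsto t+\hbar$ of $\FF(t)$.
Let $\cO_\infty$ be the local ring of $\PP^1$ at $\infty$; all $O$-notation refers to this point.

\begin{definition}\label{def:system}
Let $\cE$ be a vector bundle on $\PP^1$. Write $W$ for its space of rational sections,
$E$ for its sections over $\mathbb{A}^1$ and $E_\infty$ for its stalk at $\infty$.
A \emph{system} on $\cE$ is a $\sigma$-semilinear bijection $U\colon W\to W$ such that
\begin{equation}\label{eq:system}
  pE\sub UE\sub E,\qquad (t^{-k}U-1)E_\infty\sub t^{-2}E_\infty .
\end{equation}
For $0\leq a\leq n$, put $E_a=UE+(t-z_1)\cdots(t-z_a)E$.
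The \emph{class} of the system is given by $m_a=\dim E_{a-1}/E_a$, and its \emph{height} is $e=-\deg\cE$.
\end{definition}

Any $U$-stable $\FF(t)$-subspace $W'\sub W$ inherits a system, with lattices $E\cap W'$ and $E_\infty\cap W'$.

\begin{lemma}\label{lem:fuchs}
A system of rank $d$, class $m$ and height $e$ has $\delta(m)=d$ and $z\cdot m+\hbar e=0$.
\end{lemma}

\begin{proof}
Let $\eta$ generate $\bigwedge^dE$, so that $\omega=t^{-e}\eta$ generates $\bigwedge^dE_\infty$.
Then $U\eta=\kappa\prod_a(t-z_a)^{m_a}\eta$ for a constant $\kappa$,
while $U\omega=t^{kd}(1+O(t^{-2}))\omega$. Hence
\[
  \kappa\,(1+\hbar/t)^{-e}\prod_a(t-z_a)^{m_a}=t^{kd}\bigl(1+O(t^{-2})\bigr),
\]
and we compare the first two terms.
\end{proof}

Since $\cE$ is a sum of line bundles, we may write $W=V\otimes\FF(t)$ in such a way that
$E_\infty=V\otimes\cO_\infty$ and $E$ is a graded lattice.
Let $\lead E_a$ be the span of the leading terms at $\infty$ of the elements of $E_a$.
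These lattices form a graded chain, the \emph{leading chain}, with the same class and height as the system.
It is independent of choices, because $V=E_\infty/t^{-1}E_\infty$ and the degree $j$ part
of $\lead E_a$ is the image there of $t^{-j}E_a\cap E_\infty$.

Conversely, let $M=(V,L_a)$ be a graded chain of class $m$.
Let $\cE_M$ be the bundle with $E=L_0$ and $E_\infty=V\otimes\cO_\infty$,
and let $\cU(M)$ be the set of systems on $\cE_M$ whose leading chain is $M$.
Let $\cB$ be the group of automorphisms of $\cE_M$ of the form $1+O(t^{-1})$.
For $\phi\in\End_0M$, put
\[
 \tau(\phi)=\sum_a z_a\tr\bigl(\phi\mid L_{a-1}/L_a\bigr)+\hbar\sum_j j\tr\bigl(\phi\mid (L_0/tL_0)_j\bigr).
\]

\begin{proposition}\label{prop:lift}
The set $\cU(M)$ is non-empty if and only if $\tau=0$.
In that case it is parametrised, bijectively and polynomially, by an affine space of dimension
\[
  \dim\cB+\dim\End_0M-\tfrac12q(m).
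\]
\end{proposition}

\begin{proof}
We first parametrise the lattices $E_a$.
For each $a$, choose a decomposition $V=\bigoplus_j(V'_j\oplus V''_j)$, depending on $a$, such that
$L_{a-1}$ is generated by the $(V'_j\oplus V''_j)t^j$, while $L_a$ is generated by the $V'_jt^{j+1}$ and $V''_jt^j$.
Let $P_a$ be the projection onto $V'=\bigoplus V'_j$ along $V''=\bigoplus V''_j$.
Let $\cN_a$ be the space of
\[
  N_a=\sum_{s\geq1}N_{a,s}t^{-s},\qquad N_{a,s}V'=0,\quad N_{a,s}V''_j\sub V'_{j-s},
\]
and put $G_a=1-z_aP_at^{-1}+N_a$.

Lattices between $(t-z_a)L_{a-1}$ and $L_{a-1}$ correspond to subspaces of $V$,
by means of the chosen generators.
Such a lattice has leading lattice $L_a$ exactly when the subspace is the graph of a map $V''\to V'$
that strictly lowers the degree. That is, it equals $G_aL_a$ for a unique $N_a\in\cN_a$.
Each $G_a$ is $1+O(t^{-1})$ and so preserves leading terms.
By induction, the chains with $E_0=L_0$, $(t-z_a)E_{a-1}\sub E_a\sub E_{a-1}$ and $\lead E_a=L_a$
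are given uniquely by
\begin{equation}\label{eq:Ea}
  E_a=G_1\cdots G_aL_a .
\end{equation}
As the $z_a$ are distinct, such a chain is recovered from $E_n$ as in Definition~\ref{def:system}.

Next we parametrise $U$. Let $\Delta\in\End V$ be the degree operator of a grading $V=\bigoplus V_j$
for which the $V_jt^j$ generate $L_0$. Then $\sigma_0=(1+\hbar/t)^{-\Delta}\sigma$ fixes these generators,
and so is a semilinear bijection of $L_0$.
The semilinear bijections $U\colon L_0\to E_n$ of the form $t^k(1+O(t^{-1}))\sigma$ are therefore
\[
  U=t^kG_1\cdots G_nB\sigma_0,\qquad B=1+B_1t^{-1}+\dots\in\cB .
\]
Here $B_1$ ranges over all maps which strictly lower the filtration $V_{\leq j}$.
Since $(\sigma-1)\cO_\infty\sub t^{-2}\cO_\infty$, the second condition in \eqref{eq:system} becomes
\begin{equation}\label{eq:linear}
  B_1+\sum_aN_{a,1}=\sum_az_aP_a+\hbar\Delta .
\end{equation}
This is an affine linear equation in $B,N_1,\dots,N_n$.

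We claim that the annihilator, under the trace form, of all values of the left hand side is $\End_0M$.
A map $\phi$ annihilates all $B_1$ exactly when it preserves $L_0$, or equivalently $L_n$.
Suppose that $\phi$ preserves $L_a$. It then preserves $L_{a-1}$ exactly when its components
$V'_{j-1}\to V''_j$ vanish, that is, when it annihilates all $N_{a,1}$.
The claim follows by descending induction on $a$.
The right hand side of \eqref{eq:linear} pairs with $\phi\in\End_0M$ to give $\tau(\phi)$.
So solutions exist exactly when $\tau=0$, and they then have codimension $d^2-\dim\End_0M$.

Finally, consider $\sum_{i<i'}|j^a_i-j^a_{i'}|$. In passing from $a-1$ to $a$, it increases by
$m_a(d-m_a)-2\dim\cN_a$, and it has the same value for $a=0$ and $a=n$.
By \eqref{eq:q}, we get $\sum_a\dim\cN_a=d^2-\frac12q(m)$, which gives the stated dimension.
\end{proof}

\begin{corollary}\label{cor:lift}
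If $\FF$ is algebraically closed, then a graded chain is the leading chain of a system if and only if
$z\cdot m'+\hbar e'=0$ for the class $m'$ and height $e'$ of each indecomposable summand.
\end{corollary}

\begin{proof}
The algebra $\End_0M$ is spanned by nilpotent elements, on which $\tau$ vanishes,
and by primitive idempotents, on which $\tau$ takes the values $z\cdot m'+\hbar e'$.
\end{proof}

We need $\hbar\neq0$ only for the next result.

\begin{lemma}\label{lem:multiple}
If $m_0$ is a real root and $r\geq2$, then no indecomposable graded chain over $\CC$ has class $m=rm_0$.
\end{lemma}

\begin{proof}
Suppose that $M$ is one, of height $e$. Take $\hbar=1$ and choose $z$ with $z\cdot m=-e$ and
$z\cdot m'\notin\ZZ$ for all $m'\in\ZZ^n\smallsetminus\QQ m$.
This is possible as $\CC$ is uncountable, and it makes the $z_a$ distinct.
By Corollary~\ref{cor:lift}, there is some $U\in\cU(M)$.
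Let $D$ be the algebra of endomorphisms of $\cE_M$ that commute with $U$.
An idempotent in $D$ restricts at $\infty$ to an idempotent of the same rank in $\End_0M$, so $D$ is local.

The automorphisms of $\cE_M$ whose value at $\infty$ lies in $\Aut_0M$ form a group of dimension
$\dim\cB+\dim\End_0M$. It acts on $\cU(M)$, and the stabiliser of $U$ is $D^\times$.
Proposition~\ref{prop:lift} therefore gives $\dim D\geq\frac12q(m)=r^2$.

On the other hand, regard $(W,U)$ as a difference module over $\CC(t)$.
By Lemma~\ref{lem:fuchs}, every submodule has class in $\ZZ m_0$, so $W$ has length at most $r$.
Hom spaces between difference modules are finite dimensional over the field of constants $\CC$
(see \cite[Ch.~1]{PS}), so simple modules have only scalar endomorphisms. Hence
\[
  r^2\leq\dim D\leq\dim\End W\leq\len(W)\len(\soc W)\leq r^2 .
\]
Thus $W$ is semisimple of length $r\geq2$, while $\End W=D$ is local. This is a contradiction.
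\end{proof}

\section{Comparison with the quiver}
\label{sec:quiver}

From now on $\hbar=0$. Let $\Pi^z$ be the deformed preprojective algebra of $Q$ whose weight at a node
is the value of $z$ on the corresponding simple root.
A $\Pi^z$-module is a representation $Y$ of $Q$ with a reverse map $g^*$ for each arrow $g$,
such that $\sum_g(gg^*-g^*g)$ acts at each node by its weight.
We recall the following from \cite[\S3]{CB01}.
\begin{itemize}
\item[(L)] A representation $Y$ extends to a $\Pi^z$-module if and only if,
over the algebraic closure, each indecomposable summand has dimension vector orthogonal to $z$.
If $Y$ has dimension vector $m$, the extensions then form an affine space of dimension
$\dim\Ext^1(Y,Y)=\dim\End Y-\frac12q(m)$.
\end{itemize}
Call a system \emph{normalised} if its bundle is trivial.

\begin{proposition}\label{prop:quiver}
Over any field, the groupoid of normalised systems of class $m$
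is equivalent to that of $\Pi^z$-modules of dimension vector $m$.
\end{proposition}

\begin{proof}
A normalised system is a vector space $V$ with a polynomial $U=t^k+O(t^{k-2})$ in $(\End V)[t]$
such that $pU^{-1}$ is also polynomial.
Write $p=p_1p_2$, where $p_1=\prod_{a\leq k}(t-z_a)$, and put $c=z\cdot\beta$.
We first show that such systems are equivalent to data
\begin{equation}\label{eq:data}
\begin{gathered}
  S,S'\in\End X,\qquad C\colon X\to V,\qquad D\colon V\to X,\\
  p_1(S)=0=p_2(S'),\qquad S-S'=DC,\qquad CD=c .
\end{gathered}
\end{equation}
Whenever $S-S'=DC$, the function $w=1+C(t-S)^{-1}D$ satisfies
\begin{equation}\label{eq:w}
  w^{-1}=1-C(t-S')^{-1}D,\qquad \det w=\det(t-S')/\det(t-S).
\end{equation}
So \eqref{eq:data} gives a normalised system $U=p_1w$.
As $S$ and $S'$ have no common eigenvalue, the data are \emph{minimal}:
no non-zero $S$-stable subspace lies in $\ker C$, and no proper one contains $\img D$.
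It follows that $C$ identifies the $z_a$-eigenspace of $S$ with the image of the residue of $w$ at $z_a$.

Conversely, given $U$, write $w=U/p_1=1+\sum_{a\leq k}R_a/(t-z_a)$, so that $\sum R_a=c$ and $\rk R_a=d-m_a$.
Let $X=\bigoplus_{a\leq k}\img R_a$, with $S$ acting by $z_a$ on the $a$th summand.
Let $D=(R_a)$, let $C$ be the sum of the inclusions and put $S'=S-DC$.
These data are minimal, and minimality is unaffected by replacing $S$ with $S'$.
Since $p_2w^{-1}$ is polynomial, \eqref{eq:w} gives $CS'^ip_2(S')S'^jD=0$ for all $i,j\geq0$,
and so $p_2(S')=0$. The two constructions are mutually inverse.
By \eqref{eq:w}, the eigenvalue $z_a$ of $S'$ has multiplicity $m_a$, for $a>k$.

The passage from \eqref{eq:data} to $\Pi^z$ is the usual one (cf.\ \cite{CB03}).
Put $V$ at the extra node and $X_k=X$ at the node $k$, and define
\[
  X_{j-1}=(S-z_j)X_j\quad(1<j\leq k),\qquad X_j=(z_j-S')X_{j-1}\quad(k<j<n).
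\]
The arrows of $Q$ act by the inclusions and by $D$. The reverse maps are $S-z_j$, $z_j-S'$ and $-C$.
The relations of $\Pi^z$ hold and the dimension vector is \eqref{eq:v}.
In the other direction, take any $\Pi^z$-module and work inwards along the two long arms.
At each step $g^*g$ is killed by a product of linear factors whose roots are non-zero differences
of the $z_a$. So $g$ is injective and $g^*$ is surjective, and the module has the form just described.
\end{proof}

Comparing (L) with Proposition~\ref{prop:lift} now shows that normalised graded chains
are counted by the Kac polynomials of $Q$.

\begin{proposition}\label{prop:count}
Let $\delta(m)>0$. Over any finite field $\FF$ of sufficiently large characteristic,
the absolutely indecomposable normalised graded chains of class $m$ and the
absolutely indecomposable representations of $Q$ of dimension vector $m$
have the same number of isomorphism classes.
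\end{proposition}

\begin{proof}
Write $m=rm_0$, with $m_0$ primitive in $\ZZ^n(k)$.
There are finitely many $m'$ whose simple root coordinates lie between $0$ and those of $m$.
Choose $z\in\ZZ^n$, with distinct entries, which is orthogonal to such an $m'$ exactly when $m'\in\ZZ m_0$.
These properties persist in large characteristic.

Call a normalised graded chain, or a representation of $Q$, \emph{admissible} if all its indecomposable
summands have class in $\ZZ m_0$. This is insensitive to extending the field,
since an indecomposable splits into Galois conjugates, which have equal classes.
Summands of normalised chains are normalised, and $\cB$ is trivial for such chains.
For $s\leq r$, count the objects of class $sm_0$ in the two groupoids of Proposition~\ref{prop:quiver},
each with weight $1/|\Aut|$. Using Proposition~\ref{prop:lift}, Corollary~\ref{cor:lift} and (L),
and cancelling $|\FF|^{-q(sm_0)/2}$, we get
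\begin{equation}\label{eq:count}
  \sum_M\frac{|\End_0M|}{|\Aut_0M|}=\sum_Y\frac{|\End Y|}{|\Aut Y|},
\end{equation}
where the sums are over admissible objects of class $sm_0$, up to isomorphism.

By the Krull-Schmidt Theorem, each side is the coefficient of $T^s$ in
\[
  \prod_N\ \sum_{j\geq0}\frac{|\FF_N|^{j^2}}{|\GL_j(\FF_N)|}\,T^{js_N}.
\]
Here $N$ runs over the admissible indecomposables on that side, $s_Nm_0$ is the class of $N$,
and $\FF_N$ is the residue field of its endomorphism algebra.
Let $a_s(\FF)$ be the number of absolutely indecomposable objects of class $sm_0$.
By Galois descent, the indecomposables with $s_N=s$ and $[\FF_N:\FF]=i$ correspond to Galois orbits
of size $i$ of absolutely indecomposable objects of class $(s/i)m_0$.
So each side of \eqref{eq:count} is $a_s(\FF)|\FF|/(|\FF|-1)$ plus one and the same function of the
$a_{s'}(\FF')$, for $s'<s$ and finite extensions $\FF'$ of $\FF$. The result follows by induction on $s$.
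\end{proof}

\section{The Main Theorem}
\label{sec:main}

We return to working over $\CC$. To pass from arbitrary systems to normalised ones,
we use a version of the spectral correspondence \cite{BNR}.
Call a non-zero system \emph{simple} if $W$ has no proper non-zero $U$-stable subspace.

\begin{lemma}\label{lem:spectral}
Let $(W,U)$ underlie a simple system. There is an integral projective curve $\Sigma$ with a finite map
$\pi\colon\Sigma\to\PP^1$ such that $\cL\mapsto\pi_*\cL$ is a bijection, on isomorphism classes,
from torsion-free sheaves of rank one on $\Sigma$ to systems with underlying pair $(W,U)$.
All these systems have the same class, and each $\cL$ has a twist by a line bundle
which gives a normalised system.
\end{lemma}

\begin{proof}
The algebra $\CC(t)[U]$ is a field, over which $W$ has dimension one.
The conditions \eqref{eq:system} say that $E$ and $E_\infty$ are modules over its subrings
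\[
  \CC[t,U,pU^{-1}]\qquad\text{and}\qquad\cO_\infty[t^{2-k}U-t^2].
\]
As one system exists, these are orders over $\CC[t]$ and $\cO_\infty$ respectively.
They form a coherent sheaf of algebras on $\PP^1$, and its relative spectrum $\Sigma$ gives the bijection.
The class is determined by $\det U$.

The bundle $\pi_*\cL$ is trivial exactly when $\cL'=\cL\otimes\pi^*\cO(-1)$ has no cohomology.
Twist first so that $H^1(\cL')=0$. If $H^0(\cL')\neq0$, then twisting by $\cO(-P)$, for a general
smooth point $P$, lowers $h^0$ by one and keeps $H^1=0$. Repeat until $h^0=0$.
\end{proof}

\begin{proposition}\label{prop:real}
Let $m$ be a real root of positive degree. For each $e\in\ZZ$, there is a unique indecomposable
graded chain of class $m$ and height $e$, up to isomorphism. It is narrow.
\end{proposition}

\begin{proof}
Choose $z\in\CC^n$ orthogonal to $m'\in\ZZ^n$ exactly when $m'\in\QQ m$.
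As $m$ is primitive, every system of class $m$ is simple, by Lemma~\ref{lem:fuchs}.
Likewise every $\Pi^z$-module of dimension vector $m$ is simple.

By (L), such a module is an extension of the unique indecomposable representation $Y$ of dimension vector $m$.
The extensions form an affine space of dimension $\dim\End Y-1$, on which $\Aut Y/\CC^*$ acts freely,
by simplicity. All orbits are then open, so there is only one.
By Proposition~\ref{prop:quiver}, there is exactly one normalised system of class $m$.

By Lemma~\ref{lem:spectral}, all systems of class $m$ therefore come from a single curve $\Sigma$,
which carries only one torsion-free sheaf of rank one without cohomology.
Every torsion-free sheaf of rank one, including $\cO_\Sigma$, is a twist of that sheaf.
So they are all invertible and $\Sigma$ is smooth.
A smooth curve of genus $g>0$ has infinitely many line bundles of degree $g-1$ without cohomology.
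Hence $\Sigma\isom\PP^1$. The systems of class $m$ are thus the $\pi_*\cO_\Sigma(j)$,
and comparing Euler characteristics shows that the height is $d-1-j$.
So there is one system of each height. By Corollary~\ref{cor:lift},
their leading chains are precisely the indecomposable graded chains of class $m$.

Each $E_a$ is a module over $\CC[t,U,pU^{-1}]$. So the bundle given by $E_a$ and $E_\infty$
is also the direct image of a line bundle on $\Sigma\isom\PP^1$.
Consequently none of its twists has both $H^0$ and $H^1$ non-zero.
By \eqref{eq:Ea}, this bundle is $\bigoplus_i\cO(-j^a_i)$, and so $j^a_d-j^a_1\leq1$.
\end{proof}

Write $M(m,e)$ for the completion of this chain.

\begin{theorem}\label{thm:main}
Let $m\in\ZZ^n(k)$ have degree $d>0$.
\begin{enumerate}
\item There is an indecomposable module of class $m$ in $\CM(A)$ if and only if $m$ is a root of $J_{k,n}$.
\item If $m$ is an imaginary root, then there are infinitely many, up to isomorphism.
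\item If $m$ is a real root, then there are exactly $d$, namely the $M(m,e)$ for $e\in\ZZ_d$.
The module $M(m,e)$ has profile
\[
  I_m(e)\mid I_m(e+1)\mid\dots\mid I_m(e+d-1).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $m$ is the class of an indecomposable module, and write $m=rm_0$ with $m_0$ primitive.
By Proposition~\ref{prop:degen}, it is also the class of an indecomposable graded chain.
Choose $z\in\CC^n$ orthogonal to $m'\in\ZZ^n$ exactly when $m'\in\QQ m$.
By Corollary~\ref{cor:lift}, there is a system of class $m$.
A minimal non-zero $U$-stable subspace gives a simple system,
and Lemma~\ref{lem:spectral} then gives a non-zero normalised system.
So there is a non-zero finite dimensional $\Pi^z$-module, by Proposition~\ref{prop:quiver}.
By (L) and Kac's theorem, some positive root is orthogonal to $z$, and hence is a multiple of $m_0$.
If this root is imaginary, then $m$ is an imaginary root.
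If it is real, then it equals $m_0$, and $m=m_0$ by Lemma~\ref{lem:multiple}.
This proves one direction of (1). The other follows from (2) and (3).

For (2), fix an integer $N$. A normalised graded chain of class $m$ is a family of subspaces of $\FF^d$,
indexed by the vertices and the degrees $0,\dots,k-1$.
So the existence of $N$ non-isomorphic indecomposable ones is a first order statement about $\FF$.
By Proposition~\ref{prop:count} and Kac's theorem, it holds in the algebraic closure of every
finite field of large characteristic. By the Lefschetz principle, it holds in $\CC$.
These chains all have height $0$, so their completions are indecomposable and non-isomorphic,
by Lemma~\ref{lem:complete}.

For (3), multiplying a chain by $t$ adds $d$ to its height.
So, by Lemma~\ref{lem:complete} and Proposition~\ref{prop:real}, the $M(m,e)$ are indecomposable
and fall into exactly $d$ isomorphism classes, indexed by $e\in\ZZ_d$.
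Their profiles are given by \eqref{eq:profile}.

Now let $M=(L_a)$ be any indecomposable of class $m$, and choose $\Theta$ with $\gr_\Theta M$ indecomposable.
This chain is narrow, so there are integers $j_a$ with $t^{j_a+1}\Theta\sub L_a\sub t^{j_a}\Theta$.
Thus $L_a$ is determined by the subspace $t^{-j_a}L_a/t\Theta$ of $V=\Theta/t\Theta$.
Any isomorphism $\Theta\isom V[[t]]$ lifting the identity of $V$ then identifies $M$ with $(\gr_\Theta M)^c$,
which is one of the $M(m,e)$.
\end{proof}

Recall that the \emph{enhanced dimension vector} of $N$ in $\Sub Q_k$ is
$(\dim\soc N)\beta+\sum_j(\dim N_j)\alpha_j$.

\begin{corollary}\label{cor:sub}
The enhanced dimension vectors of the indecomposables in $\Sub Q_k$ are the roots of positive degree
other than $\beta$. Such a root occurs $d$ times if it is real of degree $d$, and infinitely often otherwise.
\end{corollary}

\begin{proof}
By \cite[Thm.~4.5, \S8]{JKS}, these indecomposables correspond to those in $\CM(A)$ other than
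the projective of class $\beta$, and enhanced dimension vectors correspond to classes.
\end{proof}

\section{Reachability}
\label{sec:reach}

Let $\cC$ be the stable category of $\CM(A)$. It is Hom-finite and 2-Calabi-Yau,
every rigid object is a summand of a cluster tilting object, and all of the latter
have the same number $\rho$ of non-isomorphic indecomposable summands \cite[Rem.~4.8]{JKS}.
An object is \emph{reachable} if it lies in $\add T$, for a cluster tilting object $T$
obtained by mutations from the standard initial one.
Rank one modules are reachable, by \cite[Thm.~9.5]{JKS},
because all Pl\"ucker coordinates are cluster variables \cite{Sc}.

The following lemma is due to Cao \cite[\S4]{Cao}. We include the short proof.

\begin{lemma}\label{lem:bongartz}
Let $R$ and $X$ be reachable. If $R'\to Y\to X\to R'[1]$ is a triangle whose last map is a
left $\add R[1]$-approximation, then $R\oplus Y$ is reachable.
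The same holds for a triangle $X\to Y\to R'\to X[1]$ whose last map is a right $\add R$-approximation.
\end{lemma}

\begin{proof}
The two statements are dual, so we prove the first.
Write $Y=bX$, noting that $\add(R\oplus bX)$ does not depend on the approximation.
For any rigid $X$, the approximation property gives $\Ext^1(Y,R)=0$, and hence $\Ext^1(R,Y)=0$.
The maps $\Ext^1(Y,Y)\to\Ext^1(Y,X)\to\Ext^1(R',X)$ are then injective,
and their composite factors through $\Ext^1(R',Y)=0$. So $R\oplus bX$ is rigid.

Let $T=T_1\oplus\dots\oplus T_\rho$ be cluster tilting, and complete $R\oplus bT$ to a cluster tilting object.
The indices of the $T_i$ with respect to this object are $[bT_i]-[R'_i]$,
and they are linearly independent by \cite[Thm.~2.4]{DK}.
Thus, if $X$ is a sum of $s$ of the $T_i$, then $R\oplus bX$ has at least $s$ non-isomorphic indecomposable summands.
Taking $s=\rho$ shows that $R\oplus bT$ is cluster tilting.
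Taking $s=\rho-1$ shows that a mutation of $T$ changes it by at most one mutation.
Finally, we may take $bT=T$ when $R\in\add T$. Now apply $b$ along a sequence of mutations
from a reachable cluster tilting object containing $R$ to one containing $X$.
\end{proof}

We will apply this to images of modules over a finite dimensional algebra.
Let $I$ be a $k$-subset which is not a cyclic interval.
Grade $\Ab$ by $(\deg x_a,\deg y_a)=(0,1)$ for $a\in I$ and $(1,0)$ for $a\notin I$.
The relations are homogeneous of positive degree, so $\Ab_0$ is the path algebra
of an acyclic orientation $Q_I$ of the $n$-cycle.
The uncompleted rank one module $L_I$ is graded, and its degree $0$ part $H$
is the simple regular representation of $Q_I$ with $\CC$ at each vertex and $1$ on each arrow.

Let $\Lambda$ be the one-point coextension of $\CC Q_I$ by $H$.
A $\Lambda$-module $X$ consists of a representation $X_0$ of $Q_I$, a vector space $X_*$
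and a morphism $f\colon X_0\to H\otimes X_*$. Define a graded $\Ab$-module
\[
  \Phi X=X_0\oplus\bigl((L_I)_{\geq1}\otimes X_*\bigr),
\]
in which the arrows of degree $1$ act on $X_0$ through $f$.
The functor $\Phi$ is exact and fully faithful. Its image consists of the graded modules $Y$
for which $Y_{<0}=0$ and $Y_{\geq1}$ is a sum of copies of $(L_I)_{\geq1}$;
the map $f$ is recovered from the action of $t$.
This image is closed under extensions, since $L_I$ is rigid \cite[Prop.~5.6]{JKS}.

As $A$ is Gorenstein, $\cC$ is also its singularity category \cite{Bu}.
So, after completion, $\Phi X$ is an object of $\cC$ even when it is not Cohen-Macaulay,
and short exact sequences of $\Lambda$-modules give triangles in $\cC$.

\begin{lemma}\label{lem:ext}
For $\Lambda$-modules $X,Y$, let $F(X,Y)$ be the image of $\Ext^1_\Lambda(X,Y)$ in $\Ext^1_\cC(\Phi X,\Phi Y)$.
Then
\[
  \Ext^1_\cC(\Phi X,\Phi Y)\isom F(X,Y)\oplus F(Y,X)^* .
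\]
If $\Phi X$ is Cohen-Macaulay, then $F(X,Y)=\Ext^1_\Lambda(X,Y)$.
\end{lemma}

\begin{proof}
The space $\Ext^1_\cC(\Phi X,\Phi Y)$ consists of the maps from the first syzygy of $\Phi X$ to $\Phi Y$,
modulo those that factor through projectives.
So it is graded and is a quotient of $\Ext^1_{\Ab}(\Phi X,\Phi Y)$, with equality if $\Phi X$ is Cohen-Macaulay.
Its degree $0$ part is $F(X,Y)$.

Let $j\geq1$ and consider a graded extension $0\to(\Phi Y)(j)\to N\to\Phi X\to0$.
Then $N_{\geq0}$ is an extension of $\Phi X$ by $L_I\otimes Y_*$.
The latter is the image of $(H\otimes Y_*,Y_*,1)$, which is an injective $\Lambda$-module,
as it represents $X\mapsto\Hom(X_*,Y_*)$. So the extension splits, and there is nothing in positive degrees.

Graded $\Ab$-modules are the same as modules over $\CC[x,y]/(x^k-y^{n-k})$ which are graded by the group
$\Gamma^\vee$ of \cite[\S6]{JKS}, and $(1)$ is the shift by $\deg xy$.
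On the graded stable category of this curve singularity, the Serre functor is the shift by
$\deg x^k-\deg xy$, by Auslander-Reiten duality (\cite{AR}, \cite[\S3]{IT}).
The functor $[2]$ is the shift by $\deg x^k$, by matrix factorisation \cite{Ei}. Hence
\[
  \Ext^1_\cC(\Phi X,\Phi Y)_j\isom\Ext^1_\cC(\Phi Y,\Phi X)_{-1-j}^{\,*} .
\]
So the degree $-1$ part is $F(Y,X)^*$, and there is nothing in lower degrees.
\end{proof}

A one-point coextension of a tame hereditary algebra by a simple regular module is quasi-tilted \cite{LS}.
We use two consequences, which hold for both $\Lambda$ and $\Lambda^{op}$.
First, each indecomposable module has projective or injective dimension at most one \cite[Ch.~II]{HRS}.
Second, the derived category is that of a hereditary category \cite[Ch.~II]{HRS}.
Hence an indecomposable $X$ has $\Ext^2(X,X)=0$, a rigid indecomposable has $\End X=\CC$,
and the summands of a silting complex can be ordered to form an exceptional sequence \cite[\S3]{AI}.
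This gives the following version of Schofield induction.

\begin{lemma}\label{lem:schofield}
Let $X$ be a rigid indecomposable $\Lambda$-module which is not simple.
Then $X$ is a non-simple object of an exact abelian, extension-closed subcategory $\cW\sub\md\Lambda$
which is equivalent to the representations of a quiver with two vertices and no oriented cycles.
\end{lemma}

\begin{proof}
By duality, we may assume that $X$ has projective dimension at most one,
and identify it with a two-term complex of projectives.
A basis of $\Hom(\Lambda,X)$ gives a triangle $\Lambda\to X^s\to C\to\Lambda[1]$.
Since $\End X=\CC$, we have $\Hom(C,X[i])=0$ for all $i$.
The triangle also gives $\Hom(X\oplus C,C[1])=0$, so $X\oplus C$ is a two-term silting complex.

The module $H^0C$ is the cokernel of $\Lambda\to\End_\CC X$, which is non-zero as $X$ is not simple.
Among the indecomposable summands of $C$ with $H^0\neq0$, choose one, $C_1$, that receives no non-zero
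map from the others. Let $C'$ be the sum of all the indecomposable summands of $C$ not isomorphic to $C_1$, and put
\[
  \cW=\{Y\in\md\Lambda : \Hom(C',Y)=0=\Hom(C',Y[1])\}.
\]
The presilting complex $C'$ is two summands short of being silting.
By $\tau$-tilting reduction (\cite{Ja}, \cite[Thm.~4.12]{DIRRT}), $\cW$ is exact abelian and extension-closed.
Moreover it is the module category of an algebra with two simples which is a quotient of the
endomorphism algebra of a two-term silting complex.
The quiver of this algebra has no oriented cycles, and so the algebra is its path algebra.

Clearly $X\in\cW$. Put $Y=H^0C_1$. For a two-term complex $P$, the map
$\Hom(P,C_1[i])\to\Hom(P,Y[i])$ is onto for $i=0,1$, and $\Hom(P,Y)=\Hom(H^0P,Y)$.
By the choice of $C_1$, it follows that $Y\in\cW$.
But $Y$ is a non-zero quotient of $X^s$ with $\Hom(Y,X)=0$, so $X$ is not simple in $\cW$.
\end{proof}

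\begin{proposition}\label{prop:reach}
If $X$ is a rigid indecomposable $\Lambda$-module, then $\Phi X$ is reachable.
\end{proposition}

\begin{proof}
We use induction on $\dim X$. If $X$ is simple, then $\Phi X$ is $tL_I\isom L_I$ or a simple $A$-module.
A simple $A$-module is the quotient of a rank one module by a projective
(by \cite[Thm.~4.5]{JKS} and cyclic symmetry). So in both cases $\Phi X$ is isomorphic in $\cC$ to a rank one module.

Otherwise, take $\cW$ as in Lemma~\ref{lem:schofield}.
Let $P^0,P^1,\dots$ be its indecomposable preprojective objects and $J^0,J^1,\dots$ its preinjective ones,
in their usual order, so that $P^0$ and $J^0$ are the two simple objects.
The module $X$ is in one of these lists. Both simple objects are rigid and are proper subquotients of $X$,
so $\Phi P^0$ and $\Phi J^0$ are reachable by induction.

Suppose that $\Phi P^i$ is reachable and $P^i\neq J^0$. Form the universal extension
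\[
  0\to P^i\otimes\Ext^1(J^0,P^i)^*\to Y\to J^0\to0 .
\]
Since $\Ext^1(P^i,J^0)=0$, Lemma~\ref{lem:ext} shows that the components of the connecting map
span $\Ext^1_\cC(\Phi J^0,\Phi P^i)$. So $\Phi Y$ is reachable, by Lemma~\ref{lem:bongartz}.
Now $Y\oplus P^i$ is rigid in $\cW$, so $Y$ is a sum of copies of $P^i$ and one of its neighbours in the list.
The dimension vector of $Y$ shows that this neighbour occurs and is $P^{i+1}$. Hence $\Phi P^{i+1}$ is reachable.

The preinjective objects are treated dually, using the universal extensions
$0\to P^0\to Y\to J^i\otimes\Ext^1(J^i,P^0)\to0$ and the second part of Lemma~\ref{lem:bongartz}.
\end{proof}

\section{Categorification}
\label{sec:cat}

Let $m$ be a real root of degree $d>0$. The narrow chain underlying $M(m,e)$ has the form
\[
  L_a=t^{j_a}\bigl(X_a\oplus tV[t]\bigr),\qquad j_a=\lfloor(e+m_1+\dots+m_a)/d\rfloor,
\]
for subspaces $X_a\sub V$. We call this subspace configuration $X(m,e)$.

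\begin{theorem}\label{thm:clusvar}
The weight of every cluster variable in $\CC[G_{k,n}]$ is a root of $J_{k,n}$.
Furthermore, let $m$ be a real root of degree $d>0$.
\begin{enumerate}
\item Every rigid indecomposable module of class $m$ is reachable.
\item The map $M\mapsto\psi_M$ is a bijection from the isomorphism classes of all
rigid indecomposable modules of class $m$ to the cluster variables of weight $m$.
\item These modules are the $M(m,e)$ for which $X(m,e)$ has only scalar endomorphisms.
In particular, at most $d$ cluster variables have weight $m$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Prop.~9.3, Thm.~9.5]{JKS}, the map $\psi$ is a bijection from the reachable rigid indecomposables
to the cluster variables, and $\psi_M$ has weight $[M]$.
So the first assertion follows from Theorem~\ref{thm:main}, and (2) follows from (1).

For (1) and (3), it suffices by Theorem~\ref{thm:main} to consider $M=M(m,e)$, and we may assume that $d\geq2$.
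Put $I=I_m(e)$. By \eqref{eq:chain}, we have $X_{a-1}\sub X_a$ for $a\in I$ and $X_a\sub X_{a-1}$ for $a\notin I$.
If $I$ were a cyclic interval, then the $X_a$ would form two flags. These have a common adapted basis,
so $M$ would decompose. Hence Section~\ref{sec:reach} applies:
the configuration $X=X(m,e)$ is an indecomposable $\Lambda$-module with $X_*=V$, and $M$ is the completion of $\Phi X$.
By Lemma~\ref{lem:ext},
\[
  \dim\Ext^1_A(M,M)=2\dim\Ext^1_\Lambda(X,X).
\]
If $M$ is rigid, then so is $X$, and (1) follows from Proposition~\ref{prop:reach}.

Put $u_a=\dim X_a$, so that $m_a=u_{a-1}-u_a$ for $a\notin I$ and $m_a=d+u_{a-1}-u_a$ for $a\in I$.
The Euler form of the coextension $\Lambda$ gives
\begin{align*}
 \langle X,X\rangle_\Lambda&=d^2+\langle X_0,X_0\rangle_{Q_I}-d\,\langle X_0,H\rangle_{Q_I}\\
 &=d^2+\tfrac12\sum_a(u_{a-1}-u_a)^2+d\sum_{a\in I}(u_{a-1}-u_a)=\tfrac12q(m)=1 .
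\end{align*}
Since $\Ext^2_\Lambda(X,X)=0$, we get $\dim\Ext^1_\Lambda(X,X)=\dim\End X-1$, which proves (3).
\end{proof}

By Lemma~\ref{lem:bongartz}, a rigid direct sum of reachable objects is reachable.
So $\psi_M$ is a cluster monomial for every rigid $M$ whose indecomposable summands have real root classes.

\begin{example}
The $d$ modules attached to a real root need not all be rigid.
Take $k=4$, $n=8$ and the real root $m=(2,1,2,1,1,2,1,2)$, of degree $3$.
Then $M(m,0)$ has profile $2468\mid1368\mid1357$, and the proper subspaces in $X(m,0)$
are two lines and two planes in $\CC^3$.
There is an endomorphism of rank one which kills both lines and has image in both planes.
So $M(m,0)$ is not rigid. Thus the multiplicity $d$ in Theorem~\ref{thm:main}
counts all indecomposables, and it coincides with the number of cluster variables in finite type
because all indecomposables are then rigid.
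\end{example}

\begin{remark}
Rigid indecomposables whose class is an imaginary root do exist \cite[\S8]{JKS}.
They are not narrow, since a narrow rigid indecomposable has $q=2$ by the calculation above.
By Theorems~\ref{thm:main} and~\ref{thm:clusvar}, they are the only indecomposables
for which reachability is still in question.
\end{remark}

\end{document}
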